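\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\an}{\mathrm{an}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Log}{\mathrm{Log}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\numberwithin{equation}{section}

\begin{document}

\title[Generic asymptotics for Calabi-Yau degenerations]{Generic asymptotics for all polarized degenerations of Calabi-Yau metrics}
\author{Claude}
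\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Ricci-flat K\"ahler metrics of an arbitrary collapsing polarized degeneration of Calabi-Yau $n$-folds, on a region which carries asymptotically all of the volume. If the essential skeleton has dimension $m$, the metrics in the polarization class converge there to products $\R^m\times Y$. Here $Y$ is a Calabi-Yau $(n-m)$-fold with canonical singularities, whose K\"ahler class is an affine function of the gradient of the non-archimedean Calabi-Yau potential. Over the regular part of $Y$ the convergence is smooth on local covers. This proves the generalized Calabi ansatz, which was known for $m=n$ and for special families. The variety $Y$ is selected by the minimal model program, and the estimates are proved by blowup and contradiction, using a heat flow gradient estimate which does not see the singularities of $Y$.
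\end{abstract}

\maketitle

\section{Introduction}

The Ricci-flat K\"ahler metrics constructed by Yau \cite{Ya} can collapse in two ways: the K\"ahler class can degenerate, or the complex structure can. When the class shrinks the fibers of a holomorphic fibration, Hein and Tosatti \cite{HT2} have described the metrics to all orders away from the singular fibers. When the complex structure degenerates and the polarization is fixed, there is no fibration to start from. The expected picture, known as the generalized Calabi ansatz, is that three scales appear over most of the manifold: a long real base of some dimension $m$, a Calabi-Yau $(n-m)$-fold of unit size, and a small $m$-torus. For $m=n$ this is the metric Strominger-Yau-Zaslow conjecture, recently proved by Li \cite{Li4} using work of Blum-Liu \cite{BL}. For $0<m<n$ it has been verified only in special families. In this paper we prove it for every polarized degeneration. In this generality the middle factor has to be allowed to be singular, and part of the problem is to find it.

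\subsection{Setup}

Let $C$ be a smooth complex algebraic curve with a local coordinate $t$ at a point $0$. Let $X\to C\setminus\{0\}$ be a smooth projective family of connected $n$-folds $X_t$ with trivial canonical bundle, and let $L$ be a relatively ample line bundle. We shrink $C$ freely. Let $\omega_t$ be the Ricci-flat K\"ahler metric in $2\pi c_1(L|_{X_t})$, let $\mu_t$ be its volume form normalized to mass one, and put
\[
T=-\log|t|,\qquad \eta_t=T^{-1}\omega_t .
\]

After a finite base change there is a semistable model. The \emph{essential skeleton} $B$ is the subcomplex of its dual complex spanned by the components along which a relative holomorphic volume form $\Omega$ has its worst pole \cite{KS,NX}. Let $m=\dim B$. The case $m=0$ is volume noncollapsed and is covered by \cite{DS}, so we assume that $1\leq m\leq n$. Then the diameters of $(X_t,\eta_t)$ are bounded \cite{LT1}.

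The local equations of the components of the central fiber define logarithm maps $\Log_t$ from $X_t$ to the dual complex. They push $\mu_t$ forward to measures which converge to a probability measure $\mu$ on $B$, a constant multiple of Lebesgue measure on each $m$-face \cite{BJ}. Let $\vp$ be the non-archimedean Calabi-Yau potential of Boucksom-Favre-Jonsson \cite{BFJ1}, that is, the continuous plurisubharmonic potential on the Berkovich space $X^\an$ whose Monge-Amp\`ere measure is $(L^n)\mu$. It is convex on each face of $B$.

\subsection{Collapsing at all scales}

Our first theorem identifies the Gromov-Hausdorff limits at generic points, from the scale of the diameter down to the scale of the polarization.

\begin{mtheorem}\label{A}
There is an open set $B^\circ\subset B$ of full measure, contained in the open $m$-faces, on which $\vp$ is real analytic and $g=D^2\vp$ is positive definite. Each point of $B^\circ$ has a neighborhood $U$ for which the following exist, after a finite base change:
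\begin{itemize}
\item a projective variety $Y$ of dimension $n-m$ with canonical singularities and trivial canonical bundle;
\item classes $A_p\in N^1(Y)_\R$, depending affinely on $p\in\R^m$ and ample for $p\in\nabla\vp(U)$;
\item open sets $X_t(U)\subset X_t$ which differ from $\Log_t^{-1}(U)$ by sets of $\mu_t$-measure $o(1)$, and smooth maps $x:X_t(U)\to U$.
\end{itemize}
These have the following properties.
\begin{enumerate}
\item On $U$ we have
\begin{equation}\label{MA}
\det(D^2\vp)\,\big(A_{\nabla\vp}^{\,n-m}\big)=\mathrm{const}.
\end{equation}
\item The maps $x:(X_t(U),d_{\eta_t})\to(U,d_g)$ are $o(1)$-Gromov-Hausdorff approximations.
\item Let $y_t\in X_t(U)$ with $x(y_t)\to x_0\in U$. If $\lambda_t\to0$ and $\lambda_tT\to\infty$, then $(X_t,\lambda_t\omega_t,y_t)$ converges to $\R^m$.
\item For such $y_t$, every pointed Gromov-Hausdorff limit of $(X_t,\omega_t,y_t)$ is isometric to
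\[
\R^m\times Y_{x_0}.
\]
Here $Y_{x_0}$ is the metric completion of $Y^\reg$ for the singular Ricci-flat K\"ahler metric $\omega_{Y,x_0}\in2\pi A_{\nabla\vp(x_0)}$ of \cite{EGZ}, and it is compact.
\end{enumerate}
\end{mtheorem}

A base change only rescales $T$, $x$ and $\vp$, and does not affect the metrics $\omega_t$. Given $\delta>0$, finitely many of the sets $X_t(U)$ cover all but a fraction $\delta$ of the volume of $X_t$ for small $t$. The variety $Y$ is birational to a minimal stratum of the semistable model, but it is in general not one of these strata, and it may change with $U$. It cannot always be smooth: consider the product of the Tate curve with a family of polarized $K3$ surfaces which acquires a node.

\subsection{Previous work}

For $m=n$, the conjectures of Kontsevich-Soibelman \cite{KS} and Gross-Wilson \cite{GW} predict a collapse to a real Monge-Amp\`ere metric. Li \cite{Li1} reduced the generic part of this statement to a comparison property of $\vp$. He proved this property in \cite{Li4}, using the valuatively independent bases of Blum-Liu \cite{BL}. Thus the case $m=n$ of our theorems, where $Y$ is a point, is essentially due to him.

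For $m=1$, gluing constructions describe the metrics on the whole manifold for certain collapsing $K3$ surfaces \cite{HSVZ}, and for hypersurfaces degenerating to a transverse union of two hypersurfaces \cite{SZ}. For general $m$, the ansatz and the equation \eqref{MA} were proposed by Li \cite{Li1}, and were used by Collins-Li \cite{CL} to construct complete metrics. For the hypersurfaces $F_0\cdots F_m+tF=0$ with generic coefficients, Li \cite{Li2} proved uniform convergence of the potentials, and Li-Tosatti \cite{LT2} improved this to convergence of the metrics on the generic region. In these examples $Y$ is a smooth complete intersection which is visible in the equations.

For an arbitrary degeneration, the best result known to us is Li's theorem \cite{Li3} that the potentials of $\eta_t$ converge uniformly to $\vp$ in the hybrid topology. The factor $Y$ contributes only $O(T^{-1})$ to these potentials, so it is invisible in that statement. We use \cite{Li3} and \cite{BL} as inputs.

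\subsection{Smooth asymptotics}

The torus factor does not appear in Theorem \ref{A} because it has collapsed. It appears when we pass to local covers, and there the convergence is smooth.

\begin{mtheorem}\label{B}
In Theorem \ref{A}, $Y$ is a stratum of the central fiber of a model $\cY$ of $X$, and $X_t(U)$ converges to $Y$ inside $\cY$. Each point of $Y^\reg$ has a neighborhood in $\cY$ with holomorphic coordinates $(z_0,\dots,z_m,w)$ in which $t=z_0\cdots z_m$. Let $x_t\to x_0\in U$, and use the multivalued coordinates
\[
\zeta_i=T^{-1/2}(\log z_i-Tx_{t,i}),\qquad 1\leq i\leq m,
\]
together with $w$ on $X_t$. Then
\[
\omega_t\longrightarrow\frac{\sqrt{-1}}{2}\sum_{i,j}\vp_{ij}(x_0)\,d\zeta_i\wedge d\bar\zeta_j+\omega_{Y,x_0}
\]
in $C^\infty_{\rm loc}$, with $\zeta$ ranging over $\C^m$.
\end{mtheorem}

The coordinates $\zeta_i$ have periods $2\pi\sqrt{-1}\,T^{-1/2}$. So the base, the variety $Y$ and the torus have sizes $T^{1/2}$, $1$ and $T^{-1/2}$, as the ansatz predicts. If $Y$ is smooth, which is automatic for $m\geq n-1$, the curvature of $\omega_t$ is therefore uniformly bounded over compact subsets of $U$. For threefolds, the middle factor is a point if $m=3$, an elliptic curve if $m=2$, and an abelian surface or a $K3$ orbifold if $m=1$.

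We make no claim about the null set $B\setminus B^\circ$, and we do not prove that $Y_{x_0}$ is homeomorphic to $Y$. Also, Theorem \ref{B} controls derivatives at the scale of $Y$. It is not an expansion to all orders in the sense of \cite{HT2}.

\subsection{Overview of the proofs}

The first task is to find $Y$. At almost every point of $B$, the gradient of $\vp$ is a totally irrational point in the interior of the set of slopes of sections. We run the minimal model program for a real divisor with this slope. By irrationality, the result is an ample model for all nearby slopes as well, and $Y$ is a minimal log canonical center of it. We then show that near $Y$ the potential of $\eta_t$ is asymptotically a function of $x$. This comparison property fails for general plurisubharmonic potentials, and its proof uses that the variety is Calabi-Yau.

The second task is to pass from the scale $1$ to the scale $T^{-1/2}$ of $\eta_t$. Near the singularities of $Y$ there is no approximate solution against which to linearize, so we never linearize. Instead we show that the heat flow of $\eta_t$ moves $x$ by a negligible amount and makes it almost $1$-Lipschitz, with the \emph{sharp} constant, at any scale where the potential has quadratic growth. The only geometric input is that the Ricci curvature is nonnegative.

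We then argue by blowup and contradiction, in the spirit of \cite{HT1,HT2}. At a scale much larger than $T^{-1/2}$ the limit is a convex function $f$ on $\R^m$. The gradient estimate gives $D^2f\geq g$, and the comparison principle gives $\det D^2f\leq\det g$, so $f$ is the expected quadratic. At the scale $T^{-1/2}$ the limit lives on $\C^m\times Y$. There the gradient estimate bounds the volume form along $Y$ from one side, and cohomology forces equality. This last step adapts an idea of Tosatti-Weinkove-Yang \cite{TWY}.

\subsection{Organization of the paper}

Section \ref{s:model} selects the local model. Section \ref{s:eq} proves the uniform convergence of the potentials near $Y$ and derives \eqref{MA}. Section \ref{s:blowup} contains the gradient estimate and the blowup argument. Theorems \ref{A} and \ref{B} are proved in Section \ref{s:main}. Throughout, $dd^c=2\sqrt{-1}\partial\bar\partial$, and $C$ also denotes constants independent of $t$.

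\section{Selection of a local model}\label{s:model}

\subsection{Non-archimedean background}

We work over $K=\C(\!(t)\!)$ with $|t|=e^{-1}$, and view $B\subset X^\an$ as a set of monomial valuations. Fix an extension $\cL$ of $L$ to a semistable model. For a nonzero section $s$ of $kL$ put $\ell_s=k^{-1}\log|s|_{\cL}$. A continuous psh function on $X^\an$ is a uniform limit of \emph{Fubini-Study functions} $\max_a(\ell_{s_a}+c_a)$, where the finitely many $s_a$ have no common zero.

A $\Q$-Cartier extension $\cM$ of $L$ to a normal model defines a function $\psi_\cM$ on $X^\an$. A section $s$ of $kL$ extends to $k\cM$ if and only if $\ell_s\leq\psi_\cM$ at the components of the central fiber. If $\cM$ is semiample, then $\psi_\cM$ is the maximum of the $\ell_s$ over the sections of $k\cM$, for $k$ sufficiently divisible.

On an $m$-face with local equation $t=z_0\cdots z_m$ we use the coordinates $x_i=\log|z_i|$, $1\leq i\leq m$. Each $\ell_s$ is convex and rational piecewise affine on the face. A point of the open face is \emph{generic} if $1,x_1,\dots,x_m$ are linearly independent over $\Q$. Near a generic point $\ell_s$ is affine, and this affine function is determined by its value at the point. We call its gradient the \emph{slope} of $s$.

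We use the following results.
\begin{enumerate}
\item[(N1)] Continuous psh functions are convex and uniformly Lipschitz on the faces of $B$ \cite[Thm.~6.1]{BFJ2}.
\item[(N2)] If $\ell_s+c\leq\vp$ on $B$, then the same holds on $X^\an$ \cite[Lemma 8.4]{BFJ1}.
\item[(N3)] Let $f$ be a model function, for instance any rational piecewise affine function on a dual complex. The largest psh minorant of $\vp+\ve f$ is continuous, and equals $\vp+\ve f$ outside a set of $\mu$-measure $O(\ve)$. See \cite[proof of Cor.~7.3]{BFJ1} and \cite[\S2]{Li4}.
\item[(N4)] There are Hermitian metrics $|\cdot|_t$ on $L|_{X_t}$ with curvature $\omega_t$ such that, for every algebraic section $s$ of $kL$, the functions $|s|_t^{1/kT}$ converge to $e^{\ell_s-\vp}$ in the hybrid topology \cite{Li3}. Consequently, if a function $\max_a(\ell_{s_a}+c_a)-\vp$ is bounded above or below by a constant on $X^\an$, then $\max_a((kT)^{-1}\log|s_a|_t+c_a)$ obeys the same bound on $X_t$ up to $o(1)$.
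\item[(N5)] For $k$ sufficiently divisible, $H^0(X_K,kL)$ has a basis $\theta_q$ such that $|\sum a_q\theta_q|=\max_q|a_q\theta_q|$ at every point of $B$, for all $a_q\in K$ \cite{BL}.
\end{enumerate}
Sections over $K$ can be approximated $t$-adically by algebraic ones, and we do so without comment before applying (N4).

\subsection{Generic slopes}

The use of (N3) in the next lemma follows the approach of \cite{Li4}.

\begin{lemma}\label{slopes}
Almost every $x\in B$ is generic, is a point of differentiability of $\vp$, and has the following properties.
\begin{enumerate}
\item $\nabla\vp(x)$ is interior to the convex hull of the slopes at $x$ of finitely many sections.
\item $\nabla\vp(x)$ lies on no rational affine hyperplane.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a face, and apply (N3) with $f=\pm x_i$ on it and $\ve=2^{-j}$. By the Borel-Cantelli lemma, for almost every $x$ there is an $\ve$ for which all $2m$ minorants touch their obstacles at $x$. Being convex, they are differentiable at $x$, with gradients $\nabla\vp(x)\pm\ve e_i$. Approximate them by Fubini-Study functions. The slope of a section which realizes the maximum at $x$ is a subgradient of the approximating function, so it is close to $\nabla\vp(x)\pm\ve e_i$. This proves (1).

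If (2) fails on a set of positive measure, then after an integral change of coordinates $\partial_1\vp$ equals a constant $c$ on such a set. On each line parallel to $e_1$, the set where the derivative of $\vp$ equals $c$ is an interval. By Fubini's theorem there is an $a\in\Q$ such that the open intervals of this kind which cross $\{x_1=a\}$ have a union of positive measure. Take $f=-|x_1-a|$. On each of these intervals $\vp+\ve f$ is concave and not affine, so no convex minorant touches it there. This contradicts (N3) as $\ve\to0$.
\end{proof}

\subsection{Minimal strata}

Normalize $\Omega$ by a power of $t$ so that $\Omega\wedge dt/t$ has log poles along the components belonging to $B$. A \emph{crepant model} is a normal projective extension $\cY\to C$ of $X$ such that $(\cY,\cY_{0,\red})$ is log canonical (lc) and $\Omega\wedge dt/t$ generates $K_\cY+\cY_{0,\red}$. The components of $\cY_0$ are then rational points of $B$.

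The minimal model program turns a semistable model into a $\Q$-factorial dlt crepant model. It does not change the model near the generic points of the strata belonging to $B$ \cite{NX}. Every crepant model has a $\Q$-factorial dlt modification, which can be required to extract any finite set of rational points of $B$ \cite[\S1.4]{Ko}.

For small $\ve>0$ the pair $(\cY,\cY_{0,\red}-\ve\cY_0)$ is klt with trivial log canonical class. Thus \cite{BCHM} applies, on a $\Q$-factorial crepant model, to any $\R$-divisor extending $L$. Its minimal model program ends with a crepant model on which the divisor is semiample, and is an isomorphism outside the stable base locus.

\begin{lemma}\label{strata}
Let $Y$ be the center of a generic point $x\in B$ on a crepant model $\cY$. Suppose that $(\cY,\cY_{0,\red})$ is snc at the generic point of $Y$, and that the components $E_0,\dots,E_m$ containing $Y$ are $\Q$-Cartier. Then:
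\begin{enumerate}
\item $Y$ has dimension $n-m$, canonical singularities and trivial canonical bundle. Every lc center which meets $Y$ contains $Y$.
\item The pair is snc at every point of $Y^\reg$.
\item Let $\cM$ be a line bundle on $\cY$ extending $kL$, and let $s$ be a section of $kL$ with $|s|_\cM(x)=1$. Then the initial term of $s$ at $x$ is a regular section of $\cM|_Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a dlt modification, the center of $x$ is a stratum of dimension $n-m$. It is minimal because $\dim B=m$. By \cite[Cor.~4.42]{Ko}, its image $Y$ is a minimal lc center. Minimal lc centers are normal, and intersections of lc centers are unions of lc centers \cite[Ch.~7]{Ko}. This gives the last assertion of (1), and shows that $\bigcap E_i=Y$ near $Y$.

Near a point $y\in Y$, take index one covers of the $E_i$. We get a finite cover of germs $\tilde\cY\to\cY$ with a single point over $y$, on which the $E_i$ become Cartier. It is \'etale in codimension one and at the generic point of $Y$. The space $\tilde\cY$ is Cohen-Macaulay, since it carries a klt pair. So the complete intersection $\tilde Y=\bigcap\tilde E_i$, being generically reduced, is reduced. Its components are minimal lc centers, so it is normal.

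By adjunction, the residue of $\Omega$ generates $K_{\tilde Y}$. This residue is the pullback of the residue $\Omega_Y$ on $Y$. Along a divisor $D\subset Y$ with ramification index $e$ we thus have $e\,\mathrm{ord}_D\Omega_Y+e-1=0$, which forces $e=1$ and $\mathrm{ord}_D\Omega_Y=0$. So $\Omega_Y$ generates $K_Y$. It is holomorphic on the smooth stratum of the semistable model which is birational to $Y$, so $Y$ is canonical.

If $Y$ is smooth at $y$, then by purity $\tilde Y\to Y$ is \'etale, hence an isomorphism. The cover therefore has degree one. So $Y$ is a smooth complete intersection of the Cartier divisors $E_i$, which proves (2).

At a point of $Y^\reg$, write $s$ as a Laurent series in local equations $z_i$ of the $E_i$. Since the weights of the $z_i$ at $x$ are independent over $\Q$, the initial term is the coefficient of $z^0$, which is regular. Normality of $Y$ gives (3).
\end{proof}

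\subsection{The selection theorem}

\begin{theorem}\label{select}
For almost every $x_*\in B$, after a finite base change there are:
\begin{itemize}
\item a crepant model $\cY$ with reduced central fiber, on which the center $Y$ of $x_*$ satisfies the hypotheses of Lemma \ref{strata};
\item a $\Q$-Cartier extension $\cL_0$ of $L$ to $\cY$;
\item a rational simplex $P\subset\R^m$,
\end{itemize}
such that $\cL_p=\cL_0-\sum_{i=1}^mp_iE_i$ is relatively ample for all $p\in P$, and $\nabla\vp(x_*)$ is interior to $P$. Here $\vp$ is taken relative to $\cL_0$.
\end{theorem}

\begin{proof}
Take $x_*$ as in Lemma \ref{slopes}, and let $\mathcal S$ be the finite set of sections given there. Choose rational functions of absolute value one at $x_*$ whose residues generate the residue field of $x_*$. Write them as quotients of sections of one power of $L$, with a common denominator, and add these sections to $\mathcal S$. Finally add the products of all these sections with $t^{\pm1}$.

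Let $\Pi$ be the convex hull of the germs at $x_*$ of the $\ell_s$, $s\in\mathcal S$, in the $(m+1)$-dimensional space of affine functions. By Lemma \ref{slopes}, the interior of $\Pi$ contains a function $\ell^*$ with slope $\nabla\vp(x_*)$ which lies on no rational hyperplane of this space.

After a base change and a toroidal subdivision, $x_*$ lies in a face $\sigma$ of a semistable model on which all $\ell_s$, $s\in\mathcal S$, are affine. Let $\cX$ be the resulting $\Q$-factorial dlt crepant model. Let $E_0,\dots,E_m$ be the components corresponding to the vertices $v_i$ of $\sigma$, let $E$ be the stratum of $\sigma$, and let $F$ be the sum of the other components. For $\ell\in\Pi$ and a fixed large $N$, put
\[
\cL(\ell)=\cL+\sum_{i=0}^m\ell(v_i)E_i+NF ,
\]
where $\cL$ now denotes the strict transform. For rational $\ell$ in the interior of $\Pi$, suitable monomials in the elements of $\mathcal S$ are sections of a multiple of $\cL(\ell)$, and they define a birational map on $E$. In particular $E$ is not contained in the stable base locus of $\cL(\ell^*)$.

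Run the minimal model program for $\cL(\ell^*)$. We obtain a crepant model $\cX'$ which is isomorphic to $\cX$ at the generic point of $E$. Near $\ell^*$, the set of $\ell$ for which $\cL(\ell)$ is nef on $\cX'$ is a rational polytope \cite[Thm.~3.11.1]{BCHM}. Since $\ell^*$ lies on no rational hyperplane, it is an interior point. By the basepoint-free theorem, the $\cL(\ell)$ with $\ell$ near $\ell^*$ are all pulled back from ample divisors under one contraction $\cX'\to\cY$. Taking differences, each $E_i$ is the pullback of a $\Q$-Cartier divisor on $\cY$.

It follows that a fiber of $\cX'\to\cY$ which meets $E$ is contained in $\bigcap E_i$. Since $E$ maps birationally to its image $Y$, and the fibers are connected, the fiber over a general point of $Y$ is a point. By Zariski's main theorem the contraction is an isomorphism there. Now fix a rational $c$ near $\ell^*(0)$ and take $\cL_p=\cL(\langle p,\cdot\rangle+c)$. On $\sigma$, passing from $\cL$ to $\cL_0$ changes $\vp$ by a constant.
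\end{proof}

From now on we fix these data, and take $\ell_s$ and $\vp$ relative to $\cL_0$. We put $A_p=\cL_p|_Y$. For $\ell=\langle p,\cdot\rangle+c$ we write $\cL_\ell=\cL_p+c\,\cY_0$. We also fix a ball $U\ni x_*$, with closure in the open face $\sigma$, such that all subgradients of $\vp$ on $\overline U$ are interior to $P$.

\subsection{The comparison property}

The next proposition says that the supporting planes of $\vp$ over $U$ are realized globally, by sections which have no common zero on $Y$.

\begin{proposition}\label{compare}
For every $\ve>0$ there are finitely many rational affine functions $\ell$, with slopes in $P$ and with $\max\ell\geq\vp$ on $U$, which have the following property. For each $\ell$, some multiple $k\cL_\ell$ is generated along $Y$ by global sections $s$ satisfying $\ell_s\leq\vp+\ve$ on $X^\an$.
\end{proposition}

\begin{proof}
Let $\delta>0$. Take a $\Q$-factorial crepant model whose components $v_j$ are $\delta$-dense in $B$, and an extension $\cM$ of $L$ with $\vp(v_j)<\psi_\cM(v_j)<\vp(v_j)+\delta$ for all $j$. Run the minimal model program for $\cM$ and pass to a $\Q$-factorial dlt modification $\cX'$. Neither step changes the sections of multiples of $\cM$, and now $\cM$ is semiample.

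Thus $\psi_\cM$ is the maximum of the $\ell_s$ over all $s$ which obey the original bounds at the $v_j$. Since $\vp$ is a uniform limit of Fubini-Study functions, $\psi_\cM\geq\vp$. By (N1), $\psi_\cM\leq\vp+C\delta$ on $B$. Choose $\delta$ so that $C\delta\leq\ve$ and all slopes of $\psi_\cM$ on $U$ lie in $P$. The functions $\ell$ will be the affine pieces of $\psi_\cM$ on $U$.

Fix such an $\ell$, a generic point $x\in U$ near which $\psi_\cM=\ell$, and a sufficiently divisible $k$. Let $Y'$ be the center of $x$ on $\cX'$. Both $Y$ and $Y'$ have the residue field of $x$ as their function field. Let $V$ consist of $0$ and the initial terms at $x$ of all sections $s$ of $kL$ with $\ell_s(x)=\ell(x)$. Let $V'\subset V$ be the subspace coming from sections of $k\cM$.

By Lemma \ref{strata}(3) on $\cY$ and Serre vanishing, $V=H^0(Y,k\cL_\ell|_Y)$, and every element of $V$ comes from a section of $k\cL_\ell$ on $\cY$. By Lemma \ref{strata}(3) on $\cX'$ we have $V\subset H^0(Y',k\cM|_{Y'})$, and $V'$ generates $k\cM|_{Y'}$. So every valuation of the function field has the same minimum on $V'$ as on $V$. As $V$ has no base points on $Y$, neither does $V'$.

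It remains to lift each nonzero element of $V'$ to a section of $k\cM$ and of $k\cL_\ell$ simultaneously. Let $s=\sum a_q\theta_q$ be a lift to $k\cM$ and $s_1=\sum b_q\theta_q$ a lift to $k\cL_\ell$, in the basis of (N5). Let $c_q$ be whichever of $a_q,b_q$ has the smaller absolute value, and put $s'=\sum c_q\theta_q$. By (N5),
\[
|s'|\leq\min(|s|,|s_1|)\ \text{ on }B,\qquad |s-s'|(x)\leq|s-s_1|(x)<|s|(x).
\]
So $s'$ has the prescribed initial term. It is a section of $k\cL_\ell$, because the components of $\cY_0$ lie in $B$. Finally $\ell_{s'}\leq\vp+\ve$ on $B$, hence on $X^\an$ by (N2).
\end{proof}

\section{The limiting equation}\label{s:eq}

\subsection{Slabs and charts}

Let $p_0,\dots,p_m$ be the vertices of $P$. Choose $k$ so that each $k\cL_{p_j}$ is relatively very ample, and let $Z_j$ be a tuple of sections which embeds $\cY$. The Fubini-Study metrics give smooth metrics on the $\cL_{p_j}$. By affine extension they give metrics on all $\cL_p$, with curvature forms $\beta_p$, and $\beta_p\geq0$ for $p\in P$. Define $x:X_t\to\R^m$ by
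\[
kT\langle p_j-p_0,x\rangle=\log(|Z_j|/|Z_0|).
\]
Equivalently, $Tx_i$ is the logarithm of the norm of the canonical section of $E_i$.

Write $|\cdot|_t=|\cdot|_{\cL_0}e^{-Tv_t}$. For a smooth function $h$ on $\R^m$ we then have
\begin{equation}\label{forms}
\begin{gathered}
\eta_t=T^{-1}\beta_0+dd^cv_t,\\
\eta[h]:=T^{-1}\beta_0+dd^c(h(x))=T^{-1}\beta_{\nabla h(x)}+\sum h_{ij}\,dx_i\wedge d^cx_j .
\end{gathered}
\end{equation}
Here $\beta_0$ means $\beta_p$ with $p=0$. If $h$ is convex with gradient in $P$, then $\eta[h]\geq0$.

Fix a small neighborhood $\mathcal N$ of $Y$ in $\cY$, such that every lc center which meets its closure contains $Y$. For $U'\subset\overline U$ put
\[
X_t(U')=\{y\in X_t\cap\mathcal N:\ x(y)\in U'\}.
\]
On this set the local equations of all the $E_i$ are $O(|t|^\delta)$ for some $\delta>0$. So $X_t(\overline U)$ is compact and converges to $Y$. A \emph{slab} of radius $r$ is a set $X_t(U')$ where $U'$ is a ball of radius $r$.

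A \emph{regular chart} is a coordinate polydisc $(z_0,\dots,z_m,w)$ around a point of $Y^\reg$, with $t=z_0\cdots z_m$. These exist by Lemma \ref{strata}. In such a chart $x_i=T^{-1}\log|z_i|+O(T^{-1})$. Let $\mu_Y$ be the probability measure on $Y$ proportional to $|\Omega_Y|^2$, let $\theta_i=\arg z_i$, and write $\mu=c_\sigma dx$ on $\sigma$.

\begin{lemma}\label{measure}
In a regular chart, $\mu_t=(c_\sigma+o(1))(2\pi)^{-m}dx\,d\theta\,\mu_Y$ on $X_t(U)$. For every $\ve>0$ there is a neighborhood of $Y^\sing$ in $\cY$ which meets each slab of radius $r\geq T^{-1/2}$ in a set of measure at most $\ve r^m$, for all small $t$.
\end{lemma}

\begin{proof}
We have $\Omega_t=\pm(1+O(|t|^\delta))\,d\log z_1\wedge\dots\wedge d\log z_m\wedge\Omega_Y$, and the total mass of $|\Omega_t|^2$ is asymptotic to a multiple of $T^m$. This gives the first assertion, with the constant computed in \cite{BJ}.

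For the second, take a log resolution of $(\cY,\cY_0)$ which is an isomorphism over the snc locus, and for which the preimage of the complement of that locus is a divisor. Over $\mathcal N$ all exceptional divisors have log discrepancy $a_l>0$. In a chart of the resolution, $T^m\mu_t$ is at most $C\prod|z_l|^{2a_l}$ times the product of Haar measure in the coordinates defining the central fiber and Lebesgue measure in the others. The product runs over the exceptional coordinates.

If the chart misses the strict transform of some $E_i$, then $x\in U$ forces $|z_l|\leq|t|^{\delta'}$ for some exceptional $z_l$. The contribution of the chart is then a positive power of $|t|$. Otherwise, fix the exceptional coordinates and use $t$ to eliminate $z_0$. Up to a bounded error, $Tx$ is a translate of $(\log|z_1|,\dots,\log|z_m|)$. Integration over $z_1,\dots,z_m$ in the slab thus gives a factor at most $C(Tr)^m$. The remaining integral converges, so its part near the exceptional divisor is small.
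\end{proof}

In particular a slab of radius $r\geq T^{-1/2}$ has measure comparable to $r^m$, and $x_*\mu_t\to\mu$ on $U$. Over a Zariski open subset of $Y$, the model $\cY$ is isomorphic to the subdivided semistable model, and there $x=\Log_t+O(T^{-1})$. Hence $X_t(U)$ and $\Log_t^{-1}(U)$ differ by a set of measure $o(1)$.

\begin{lemma}\label{maxp}
There are finitely many regular charts and a constant $C$ with the following property. Let $p\in P$, let $u$ be a function on $X_t$ with $T^{-1}\beta_p+dd^cu\geq0$, and let $y\in X_t(\overline U)$ with $t$ small. Then there is a point $y'\in X_t$, in a fixed compact part of these charts, such that
\[
|x(y')-x(y)|\leq CT^{-1},\qquad u(y)\leq u(y')+CT^{-1}.
\]
\end{lemma}

\begin{proof}
By compactness it suffices to consider $y$ near a given point $y_0\in Y^\sing$. Choose local equations $f_i$ of Cartier multiples $k'E_i$ with $f_0\cdots f_m=t^{k'}$. Choose $n-m-1$ further holomorphic functions $f_l'$ which cut out a curve in $Y$ that meets $Y^\sing$, in a small closed ball around $y_0$, only at $y_0$.

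Consider the connected analytic set through $y$ on which all $f_i$ and $f_l'$ are constant. It has positive dimension and lies in $X_t$, and $x$ varies on it by $O(T^{-1})$. If $y$ is close to $y_0$, it meets the boundary of the ball only near a fixed compact subset of $Y^\reg$. Apply the maximum principle on this set to the sum of $u$ and a local potential of $T^{-1}\beta_p$.
\end{proof}

\subsection{Convergence of the potentials}

\begin{proposition}\label{C0}
We have $v_t-\vp(x)\to0$ uniformly on $X_t(U)$.
\end{proposition}

\begin{proof}
Let $\ell$ be one of the functions in Proposition \ref{compare}, and let $s_a$ be finitely many of its sections which generate along $Y$. On $X_t(U)$,
\[
\max_a(kT)^{-1}\log|s_a|_{\cL_0}\geq\ell(x)-CT^{-1}.
\]
By (N4) the left-hand side is at most $v_t+\ve+o(1)$. Taking the maximum over $\ell$ gives the lower bound for $v_t$.

For the upper bound, approximate $\vp$ within $\ve$ by a Fubini-Study function $\max_a(\ell_{s_a}+c_a)$. By (N4),
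\[
v_t\leq\max_a\big((kT)^{-1}\log|s_a|_{\cL_0}+c_a\big)+2\ve .
\]
In a regular chart, the Laurent expansion of $s_a$ gives $(kT)^{-1}\log|s_a|_{\cL_0}\leq\ell_{s_a}(x)+CT^{-1}$. So $v_t\leq\vp(x)+4\ve$ in regular charts, over a slightly larger ball than $U$. Lemma \ref{maxp}, applied to $v_t-\langle p,x\rangle$, extends the bound to all of $X_t(U)$.
\end{proof}

\subsection{The Monge-Amp\`ere equation}

For $a\in\R^m$ we write $x_a=\langle a,x\rangle$.

\begin{proposition}\label{equation}
On $U$, in the sense of Alexandrov,
\begin{equation}\label{MA2}
\frac{n!}{(n-m)!}\det(D^2\vp)\,\big(A_{\nabla\vp}^{\,n-m}\big)=(L^n)\,c_\sigma .
\end{equation}
The function $\vp$ is real analytic near almost every point of $U$. If $\chi$ is a continuous function with compact support in the open set where it is analytic, then
\begin{equation}\label{energy}
\int\chi(x)|\nabla x_a|^2_{\eta_t}\,d\mu_t\longrightarrow\int\chi\,|a|_g^2\,d\mu,\qquad |a|_g^2=\sum\vp^{ij}a_ia_j .
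\end{equation}
\end{proposition}

\begin{proof}
Fix a smooth convex function $h_0$ on $\R^m$ with gradient in the interior of $P$ and positive Hessian on $\overline U$. Then $\eta[h_0]\geq0$ on $X_t$. On $X_t(U)$ it dominates a fixed multiple of $T^{-1}\sum\beta_{p_j}+\sum dx_i\wedge d^cx_i$.

Let $\chi\in C_c^\infty(U)$, and let $\Theta$ be a product of $l\leq m$ forms $dx_i\wedge d^cx_j$. We first compute the limit of
\begin{equation}\label{basic}
T^l\int_{X_t(U)}\chi(x)\,\Theta\wedge\beta_{p_{j_1}}\wedge\dots\wedge\beta_{p_{j_{n-l}}} .
\end{equation}
By Crofton's formula, this is $(2\pi/k)^{n-l}$ times the average of $T^l\int_\Gamma\chi\Theta$, where $\Gamma$ runs over intersections of $n-l$ members of the linear systems given by the $Z_j$. These integrals are bounded by $CT^l\int_\Gamma\eta[h_0]^l$, which is a fixed intersection number. So dominated convergence applies.

If $l<m$, a generic $\Gamma$ misses $Y$, and the limit is zero. If $l=m$, a generic $\Gamma$ meets $Y$ transversally at points of $Y^\reg$, and near each of them $z_0,\dots,z_m$ are coordinates on $\Gamma$. Thus for $\Theta=\prod dx_i\wedge d^cx_i$ the limit is $(2\pi)^n(A_{p_{j_1}}\cdots A_{p_{j_{n-m}}})\int\chi\,dx$, and the other products follow by linear algebra.

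Let $h$ be smooth and convex on $\R^m$ with gradient in $P$, and put $c_0=(2\pi)^nn!/(n-m)!$. By \eqref{forms} and the limit just computed,
\begin{align*}
T^n\int\chi\,\eta[h]^n&\to c_0\int\chi\det(D^2h)\,(A_{\nabla h}^{n-m})\,dx,\\
nT^n\int\chi\,dx_a\wedge d^cx_a\wedge\eta[h]^{n-1}&\to c_0\int\chi\,\mathrm{cof}(D^2h)(a,a)\,(A_{\nabla h}^{n-m})\,dx .
\end{align*}
Replacing $\eta[h]$ by $\eta_t$ changes the left-hand sides by at most $C_\chi\sup_{X_t(U)}|v_t-h(x)|$. Indeed, integrate by parts, and use that $dd^c\chi$ and $dd^c(\chi\,dx_a\wedge d^cx_a)$ are bounded with respect to $\eta[h_0]$, and that all mixed products of $\eta_t$, $\eta[h]$ and $\eta[h_0]$ have mass $(2\pi/T)^n(L^n)$. Let $h$ run over mollifications of a convex extension of $\vp|_U$, and use Proposition \ref{C0}. This gives \eqref{MA2}, and it gives \eqref{energy} wherever $\vp$ is smooth.

By \eqref{MA2}, $\det D^2\vp$ lies between two positive constants. So at almost every point $\vp$ has a positive definite second derivative, and its small sections there are compactly contained in $U$. On such a section $\vp$ is strictly convex and $C^{1,\alpha}$ by Caffarelli's theorems. The equation then has H\"older right-hand side, so $\vp$ is $C^{2,\alpha}$, and hence real analytic \cite{Ca,Fi}.
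\end{proof}

Let $B^\circ$ be the union, over all $x_*$ as in Theorem \ref{select}, of the open subsets of $U$ on which $\vp$ is analytic. It is open and has full measure. From now on we replace $U$ by a small ball around a given point of $B^\circ$, so that $g=D^2\vp$ is smooth and positive definite on $\overline U$.

\section{Estimates down to the scale of $Y$}\label{s:blowup}

In this section, distances, gradients and Laplacians on $X_t$ are those of $\eta_t$ unless stated otherwise. We pass to subsequences $t\to0$ without changing notation.

\subsection{Compactness above the scale of $Y$}

Let $x_t\in U$, and let $r=r_t\leq1$ be scales with $r^2T\to\infty$. Put $\xi=(x-x_t)/r$. Let $O\subset\R^m$ be a ball with $x_t+rO\subset U$, and equip the slab $\{\xi\in O\}$ with the metric $r^{-2}\eta_t$ and the measure $r^{-m}\mu_t$.

\begin{lemma}\label{compact}
Let $\ell_t$ be affine functions with slopes in $P$, and suppose that $\tilde v_t=r^{-2}(v_t-\ell_t(x))$ is uniformly bounded on the slab. Along a subsequence the following hold, locally in $O$.
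\begin{enumerate}
\item There is a convex function $f$ on $O$ such that $\tilde v_t-f(\xi)\to0$ in measure, and $\tilde v_t\leq f(\xi)+o(1)$ uniformly.
\item If $F_t$ are uniformly bounded functions on the slab with $|\nabla F_t|\leq1+o(1)$, then along a further subsequence they converge in measure to a function $F(\xi)$, and $dF\otimes dF\leq D^2f$ as measures.
\item Suppose in addition that, for small $\delta$, each ball of radius $\delta$ has measure at least $c(\delta)>0$, and that $\xi$ oscillates on it by at most $C\delta+o(1)$. Then the convergence in (1) is uniform. If $f$ is smooth, so is the convergence in (2).
\end{enumerate}
\end{lemma}

\begin{proof}
In a regular chart use the coordinates $\zeta=(T^{-1}\log z-x_t)/r$ and $w$ on the universal cover. Then $\mathrm{Re}\,\zeta=\xi+o(1)$, and the periods of $\mathrm{Im}\,\zeta$ tend to zero. By \eqref{forms}, $r^{-2}\eta_t$ has a potential equal to $\tilde v_t+O((r^2T)^{-1})$. These bounded psh functions converge in $L^1_{\rm loc}$ to a psh function $f$ independent of $\mathrm{Im}\,\zeta$, and $r^{-2}\eta_t\to dd^cf$ weakly.

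The transition maps between charts converge to maps which fix $\zeta$. So the limits patch to a bounded function $f(\xi,w)$ on $O\times Y^\reg$. It is psh in $w$ and extends to the compact normal variety $Y$, so it does not depend on $w$. It is therefore a convex function of $\xi$. Lemma \ref{measure} gives convergence in measure on the slab. Hartogs' lemma gives the upper bound in regular charts, and Lemma \ref{maxp} gives it everywhere. This proves (1).

For a constant vector field $V$ in a chart, $(VF_t)^2\leq(1+o(1))\,r^{-2}\eta_t(V,JV)$, and the right-hand side converges weakly to $dd^cf(V,JV)$. So the $F_t$ are bounded in $W^{1,2}_{\rm loc}$. A limit $F$ satisfies $(VF)^2\leq dd^cf(V,JV)$. It is therefore independent of $w$, and it is independent of $\mathrm{Im}\,\zeta$ by periodicity. This proves (2).

For (3), note that $\Delta\tilde v_t\leq n$ by \eqref{forms}. Given a point $y$, let $b$ be a lower bound for $f(\xi)$ on $B_\delta(y)$. The function $u=(b-\tilde v_t)_+$ satisfies $\Delta u\geq-n$, and its average over the ball tends to zero. By the mean value inequality for nonnegative Ricci curvature, $u(y)\leq C\delta^2+o(1)$. Letting $\delta\to0$ gives the uniform lower bound for $\tilde v_t$. If $f$ is smooth, then $F$ is Lipschitz. Each ball $B_\delta(y)$ contains points where $|F_t-F(\xi)|\leq\delta$, so $|F_t-F(\xi)|\leq C\delta+o(1)$ at $y$.
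\end{proof}

\subsection{The gradient estimate}

For $p\in\nabla\vp(U)$, define a nonnegative function on $X_t(U)$ by
\[
D_p=v_t-\langle p,x\rangle-\inf_{X_t(U)}\big(v_t-\langle p,x\rangle\big).
\]

\begin{proposition}\label{gradient}
The center of $U$ has a neighborhood $U_0$ with the following property. Let $U_1\Subset U_0$, let $N_t\subset X_t(U_1)$, and let $\rho_t\to0$. Suppose that for each $y\in N_t$ there is a $p\in\nabla\vp(U_0)$ with $D_p(y)\leq C\rho_t^2$. Then there are smooth maps $\hat x:X_t\to\R^m$ such that, uniformly on $N_t$ and for all $a\in\R^m$,
\begin{equation}\label{sharp}
|\hat x-x|\leq C'\rho_t^2,\qquad|\nabla\hat x_a|\leq(1+o(1))\,|a|_{g(x)} .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: extending $x$ by subsolutions.} Let $\vp^*(q)=\max_{\overline U}(\langle q,\cdot\rangle-\vp)$. Let $q_0,\dots,q_m$ be the vertices of a small simplex whose barycenter is the gradient of $\vp$ at the center of $U$. Put $e_j=\langle q_j,\cdot\rangle-\vp^*(q_j)-\vp\leq0$, and $\lambda_*=1/(2m+2)$. By strict convexity we can choose $\delta>0$, then the simplex, and then $U_0$, so that:
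\begin{itemize}
\item $e_j<-2\delta$ on $\partial U$, and $e_j>-\lambda_*\delta/4$ on $U_0$;
\item all barycentric coordinates of points of $\nabla\vp(U_0)$ are at least $\lambda_*$.
\end{itemize}
Define
\[
u_j=\max\big(\langle q_j,x\rangle-\vp^*(q_j)-v_t,\,-\delta\big)\quad\text{on }X_t(U),
\]
and $u_j=-\delta$ elsewhere. By Proposition \ref{C0} and \eqref{forms}, these are bounded $\eta_t$-psh functions on $X_t$, with $u_j\leq o(1)$. In particular $\Delta u_j+n\geq0$ and $\int|\nabla u_j|^2d\mu_t\leq C$.

Define $\tilde x:X_t\to\R^m$ by $\langle q_j-q_0,\tilde x\rangle=u_j-u_0+\vp^*(q_j)-\vp^*(q_0)$. Then $\tilde x=x$ on $X_t(U_0)$. For $p=\sum\lambda_jq_j\in\nabla\vp(U_0)$ and $u=\sum\lambda_ju_j$, we have
\begin{equation}\label{kato}
|\Delta\tilde x|\leq C(\Delta u+n)
\end{equation}
as measures. Where some $u_j$ equals $-\delta$, we have $u\leq-\lambda_*\delta+o(1)$, which is less than the values of $u$ on $X_t(U_0)$. So the maximum of $u$ is attained where no truncation occurs, and
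\begin{equation}\label{deficit}
\max u-u\leq D_p\quad\text{on }X_t(U_0).
\end{equation}

\emph{Step 2: heat flow.} Let $H_\tau$ be the heat semigroup of $\eta_t$. By \eqref{kato} and \eqref{deficit}, at every point of $X_t(U_0)$,
\begin{equation}\label{kato2}
\int_0^\tau H_s|\Delta\tilde x|\,ds\leq C(H_\tau u-u+n\tau)\leq C(D_p+\tau).
\end{equation}
Hence
\begin{equation}\label{move}
|H_\tau\tilde x-x|\leq C(D_p+\tau).
\end{equation}
Since the Ricci curvature is nonnegative, the Li-Yau estimates \cite{LY} give $|\nabla H_sF|\leq C(n)s^{-1/2}H_{2s}|F|$. Bochner's formula gives $|\nabla H_sF|^2\leq H_s|\nabla F|^2$. For $\tau\leq\tau_0\leq1$, write
\[
H_\tau\tilde x=H_{\tau_0}\tilde x-\int_\tau^{\tau_0}H_s\Delta\tilde x\,ds ,
\]
and sum \eqref{kato2} over dyadic time intervals. We obtain
\begin{equation}\label{grad}
|\nabla H_\tau\tilde x_a|\leq\big(H_{\tau_0}|\nabla\tilde x_a|^2\big)^{1/2}+C|a|\big(\tau_0^{1/2}+\tau^{-1/2}D_p\big).
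\end{equation}

\emph{Step 3: a rough bound.} For $y\in X_t(U_0)$ and $p=\nabla\vp(x(y))$, Proposition \ref{C0} gives $D_p(y)=o(1)$ uniformly. Take $\tau_0=1$, and let $\tau\to0$ slowly. The heat kernel at time $1$ is bounded with respect to $\mu_t$, because the diameters are bounded. By \eqref{move} and \eqref{grad}, along any path in $X_t(U_0)$ the map $x$ changes by at most $C\cdot\text{length}+o(1)$.

By Bishop-Gromov, balls of fixed radius have measure bounded below. So Lemma \ref{compact}(3) applies over $U_0$, with $r=1$ and $f=\vp$. Every bounded and uniformly Lipschitz sequence of functions on $X_t$ therefore subconverges, locally uniformly over $U_0$, to a continuous function of $x$.

\emph{Step 4: the sharp bound.} Let $x(y_t)\to x_0\in\overline U_1$ and $\ve>0$. Choose a cutoff $0\leq\chi\leq1$ which equals $1$ near $x_0$, and on whose support $|a|^2_g\leq(1+\ve)|a|^2_{g(x_0)}$. Let $k_t$ be the heat kernel at time $\tau_0$ based at $y_t$, with respect to $\mu_t$.

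By Step 3, the set where $\chi(x)\neq1$, together with the complement of $X_t(U_0)$, stays at a definite distance from $y_t$. By the Gaussian upper bound, $k_t\leq\ve$ there once $\tau_0$ is small. For fixed $\tau_0$ the $k_t$ are bounded and uniformly Lipschitz. So over the support of $\chi$ they converge uniformly to a function $k(x)$ with $\int k\chi\,d\mu\leq1$. Now \eqref{energy} gives
\[
\limsup_{t\to0}H_{\tau_0}|\nabla\tilde x_a|^2(y_t)\leq\int k\chi\,|a|_g^2\,d\mu+C\ve|a|^2\leq(1+C\ve)|a|^2_{g(x_0)} .
\]
Take $\hat x=H_{\rho_t^2}\tilde x$. Apply \eqref{move} and \eqref{grad}, and let $t\to0$, then $\tau_0\to0$, then $\ve\to0$. This proves \eqref{sharp}.
\end{proof}

The proposition applies to $N_t=X_t(U_1)$ if $\rho_t\to0$ slowly. It then bounds the distance from below by $d_g-o(1)$ between nearby fibers of $x$. Lemma \ref{compact}, applied to the distance functions from points $y_t$, bounds it from above by $d_g+o(1)$. So after shrinking $U_1$ to a small $g$-geodesic ball,
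\begin{equation}\label{top}
d_{\eta_t}(y,y')=d_g(x(y),x(y'))+o(1)\qquad\text{for }y,y'\in X_t(U_1).
\end{equation}

\subsection{The blowup argument}

Fix $U_2\Subset U_1$. For $x_0\in U_2$, let $|\cdot|$ now denote the norm of $g(x_0)$, and put
\[
S_r=S_r(x_0)=\{y\in X_t(U):|x(y)-x_0|<r\}.
\]
Fix $\ve_0=1/100$. We call the scale $r$ \emph{good} at $x_0$ if $\operatorname{diam}S_r\leq3r$, and there is an affine function $\ell_r$ with
\[
\big|v_t-\ell_r(x)-\tfrac12|x-x_0|^2\big|\leq\ve_0r^2\quad\text{on }S_r .
\]
By Proposition \ref{C0}, \eqref{top} and Taylor's theorem, there is an $r_0>0$ with the following property. For each $r_1>0$ and all small $t$, every scale in $[r_1,r_0]$ is good at every $x_0\in U_2$.

\begin{lemma}\label{growth}
Let $x_t\in U_2$ and $r=r_t\to0$, and suppose that all scales in $[r,r_0]$ are good at $x_t$. Let $p_t$ be the slope of $\ell_r$. Then $p_t-\nabla\vp(x_t)\to0$. For small $t$ and all $R\in[r,r_0/2]$,
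\[
|v_t-\ell_r(x)|+D_{p_t}\leq CR^2\quad\text{on }S_R(x_t).
\]
\end{lemma}

\begin{proof}
We have $|\ell_{2\rho}-\ell_\rho|\leq5\ve_0\rho^2$ on the ball of radius $\rho$ about $x_t$, and hence $|\ell_{2\rho}-\ell_\rho|\leq5\ve_0\rho R$ on the ball of radius $R\geq\rho$. Summing over dyadic $\rho$, we get for $R=2^jr\leq r_0$
\[
\big|v_t-\ell_r(x)-\tfrac12|x-x_t|^2\big|\leq6\ve_0R^2\quad\text{on }S_R .
\]
Compare this with Proposition \ref{C0} for $R$ of small fixed size. We see that the difference between $\ell_r$ and the tangent plane of $\vp$ at $x_t$ tends to zero.

Since $6\ve_0<1/8$, the inequality also gives $v_t\geq\ell_r(x)$ on $S_{r_0/2}\setminus S_r$. On $X_t(U)\setminus S_{r_0/2}$ the same holds for small $t$, by Proposition \ref{C0} and strict convexity. So $\inf(v_t-\ell_r(x))\geq-\ve_0r^2$, and the lemma follows.
\end{proof}

\begin{proposition}\label{blowup}
Let $x_t\in U_2$, and let $r=r_t\to0$ with $r^2T\to\infty$. Suppose that all scales in $[2r,r_0]$ are good at $x_t$. Then for every fixed $R$, uniformly on $S_{Rr}(x_t)$,
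\[
v_t=\ell_t(x)+\tfrac12|x-x_t|^2+o(r^2),\qquad d_{\eta_t}(y,y')=|x(y)-x(y')|+o(r),
\]
for suitable affine functions $\ell_t$. In particular the scale $r$ is good for small $t$.
\end{proposition}

\begin{proof}
We may assume that $x_t\to x_0$. Put $g_0=g(x_0)$ and $p=\nabla\vp(x_0)$, and rescale as in Lemma \ref{compact}. By Lemma \ref{growth}, $\tilde v_t=r^{-2}(v_t-\ell_{2r}(x))$ is bounded on each $S_{Rr}$, so we get a convex limit $f$ on $\R^m$.

By the same lemma, Proposition \ref{gradient} applies on $S_{Rr}$ with $\rho_t=r$. In the rescaled picture, $\hat\xi=(\hat x-x_t)/r$ is uniformly $o(1)$-close to $\xi$, and is $(1+o(1))$-Lipschitz along paths, with respect to $g_0$. Moreover $S_{Rr}$ has measure at least $cr^m$, and for $R\geq2$ it has diameter at most $3Rr$. By Bishop-Gromov the hypotheses of Lemma \ref{compact}(3) hold. So $\tilde v_t\to f(\xi)$ locally uniformly.

Applying Lemma \ref{compact}(2) to the functions $\langle a,\hat\xi\rangle/|a|_{g_0}$, we find that
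\begin{equation}\label{lower}
D^2f\geq g_0 .
\end{equation}

Next, let $Q$ be a quadratic polynomial with $D^2Q>0$ which touches $f$ strictly from below at a point. We claim that
\begin{equation}\label{upper}
\det D^2Q\leq\det g_0 .
\end{equation}
Choose a small $\delta>0$ such that, near that point, $O=\{f<Q+\delta\}$ is relatively compact and $\{f=Q+\delta\}$ is a null set. Let $O_t$ be the corresponding part of $\{\tilde v_t<Q(\xi)+\delta\}$, and put $h(x)=\ell_{2r}(x)+r^2Q(\xi)$. Near $O_t$ the gradient of $h$ tends to $p$, so $\eta[h]\geq0$ there. The comparison principle gives
\[
\int_{O_t}\eta[h]^n\leq\int_{O_t}\eta_t^n .
\]
Multiply by $(T/2\pi)^nr^{-m}$. By uniform convergence and Lemma \ref{measure}, the right-hand side tends to $(L^n)c_\sigma|O|$. On the left we discard everything outside finitely many regular charts, and keep only the term of \eqref{forms} with $m$ Hessian factors. Exhausting $Y^\reg$, we see that the lower limit of the left-hand side is at least
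\[
\frac{n!}{(n-m)!}\det(D^2Q)\,(A_p^{n-m})\,|O| .
\]
Together with \eqref{MA2} at $x_0$, this proves \eqref{upper}.

By \eqref{lower}, $f_1=f-\frac12|\xi|^2$ is convex. Suppose that a quadratic $Q_1$ touches $f_1$ from below at a point, and let $\ell$ be a supporting plane of $f_1$ there. For small $\ve>0$, the quadratic $\frac12|\xi|^2+\ve Q_1+(1-\ve)\ell$ has positive Hessian and touches $f$ from below. After an arbitrarily small perturbation the touching is strict. So $\det(g_0+\ve D^2Q_1)\leq\det g_0$, and letting $\ve\to0$ gives $\mathrm{tr}_{g_0}D^2Q_1\leq0$. Thus $f_1$ is superharmonic as well as convex, and hence affine. This proves the statement about $v_t$.

The lower bound for the distance follows from the Lipschitz bound on $\hat\xi$. For the upper bound, apply Lemma \ref{compact}(2) and (3) to the rescaled distance function from any sequence of points of $S_{Rr}$. It converges uniformly to a function of $\xi$ which is $1$-Lipschitz with respect to $D^2f=g_0$.
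\end{proof}

\begin{theorem}\label{allscales}
There is a constant $\Lambda$ such that, for all small $t$, every scale in $[\Lambda T^{-1/2},r_0]$ is good at every point of $U_2$.
\end{theorem}

\begin{proof}
Otherwise there are sequences $t\to0$, $\Lambda_t\to\infty$ and $x_t\in U_2$ with a bad scale in $[\Lambda_tT^{-1/2},r_0]$. Choose such a scale $r_t$ which exceeds half of the supremum of the bad scales. Then $r_t\to0$ by the choice of $r_0$, we have $r_t^2T\to\infty$, and all scales in $[2r_t,r_0]$ are good. By Proposition \ref{blowup} the scale $r_t$ is good, a contradiction.
\end{proof}

\section{Proof of the main theorems}\label{s:main}

We take $U_2$ as the neighborhood in Theorems \ref{A} and \ref{B}. Let $x_t\to x_0\in U_2$, and put $p=\nabla\vp(x_0)$ and $g_0=g(x_0)$. We now use the metric $\omega_t=T\eta_t$, and put $\xi=T^{1/2}(x-x_t)$.

Apply Theorem \ref{allscales} and Lemma \ref{growth} with $r=\Lambda T^{-1/2}$. We get slopes $p_t\to p$ and functions $\hat v_t=T(v_t-\ell_r(x))$ such that $\omega_t=\beta_{p_t}+dd^c\hat v_t$. For each fixed $R$, the following hold on the slab $\{|\xi|<R\}$:
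\begin{enumerate}
\item[(i)] $|\hat v_t|\leq C_R$, and the slab has $\omega_t$-diameter at most $C_R$.
\item[(ii)] By Proposition \ref{gradient}, $\xi$ is uniformly $o(1)$-close to maps which are $(1+o(1))$-Lipschitz along paths, from $\omega_t$ to $g_0$.
\end{enumerate}
By (ii), a ball of bounded radius centered in such a slab is contained in a larger slab of bounded radius.

\begin{proof}[Proof of Theorem \ref{B}]
The assertions about $\cY$ were proved in Sections \ref{s:model} and \ref{s:eq}.

\emph{Step 1: a lower bound for $\omega_t$.} The sections $Z_j$ embed $X_t$ in the manifold
\[
M=\{[Z_0:\dots:Z_m]:\ Z_j\neq0\text{ for all }j\},
\]
which is a principal $(\C^*)^m$-bundle over a product of projective spaces. Both $\beta_{p_t}$ and $\xi$ are restrictions of objects on $M$. Put
\[
\omega_M=\beta_{p_t}+\tfrac12dd^c|\xi|^2 .
\]
Use $T^{-1/2}$ times the logarithms of fiber coordinates, suitably centered, as coordinates on local covers of $M$. On $\{|\xi|<R\}$, $\omega_M$ then converges smoothly to the product of a flat metric and Fubini-Study metrics. So it is a K\"ahler metric with curvature bounded uniformly in $t$.

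On $X_t$ put $e=\mathrm{tr}_{\omega_t}\omega_M$ and $u=\hat v_t-\frac12|\xi|^2$. Then $u$ is bounded on slabs and $\Delta u=n-e$. The Chern-Lu inequality gives $\Delta\log e\geq-C_0e$. Thus $F=e\exp(-(C_0+1)u)$ satisfies
\[
\Delta F\geq cF^2-CF .
\]
The maximum principle with a Cheng-Yau cutoff \cite{CY} on unit balls of $\omega_t$ now bounds $F$. Therefore
\begin{equation}\label{schwarz}
\omega_t\geq C_R^{-1}\omega_M\quad\text{on }\{|\xi|<R\},
\end{equation}
including near the singularities of $Y$.

\emph{Step 2: smooth limits.} In a regular chart, with the coordinates $(\zeta,w)$ of Theorem \ref{B}, we have $\mathrm{Re}\,\zeta=\xi+o(1)$. The restriction of $\omega_M$ converges smoothly to a product K\"ahler metric. By Lemma \ref{measure} and \eqref{MA2}, the volume form $\omega_t^n$ converges to that of
\[
\omega_P=\frac{\sqrt{-1}}2\sum\vp_{ij}(x_0)\,d\zeta_i\wedge d\bar\zeta_j+\omega_{Y,x_0}.
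\]
This convergence is smooth, since the densities are squared moduli of holomorphic functions.

With \eqref{schwarz}, the metrics $\omega_t$ are thus uniformly Euclidean on compact sets. They are Ricci-flat, so all their derivatives are bounded \cite[Prop.~2.3]{HT1}. Along a subsequence $\hat v_t\to\hat v$ smoothly in each chart. The limit $\hat v(\xi,w)$ is a function on $\R^m\times Y^\reg$ which is bounded for bounded $\xi$. The limit metric $\omega_\infty=\beta_p|_Y+dd^c\hat v$ on $\C^m\times Y^\reg$ satisfies $\omega_\infty^n=\omega_P^n$.

\emph{Step 3: the limit is $\omega_P$.} Write the Hermitian matrix of $\omega_\infty$ in blocks according to $\C^m\times Y$. Let $G_Y$ be the block along $Y$, and let $N$ be the $\C^m$-block of the inverse matrix. We normalize these so that $N=g_0^{-1}$ for $\omega_P$. By (ii), $\mathrm{Re}\,N\leq g_0^{-1}$. Concavity of $\log\det$ gives
\[
\det N\leq\det\mathrm{Re}\,N\leq(\det g_0)^{-1}.
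\]
Since $\det G_Y=\det N\cdot\det\omega_\infty$, we conclude that for every $\zeta$,
\[
\big(\omega_\infty|_{\{\zeta\}\times Y}\big)^{n-m}\leq\omega_{Y,x_0}^{\,n-m}\quad\text{on }Y^\reg .
\]
Both sides are Monge-Amp\`ere measures of currents with bounded potentials in the class $2\pi A_p$. They have the same mass on $Y^\reg$, so they are equal.

By the uniqueness theorem of \cite{EGZ}, $\hat v(\xi,w)=\rho(w)+f(\xi)$, where $\rho$ is a potential of $\omega_{Y,x_0}$. So $\omega_\infty$ is a product. Then (ii) gives $D^2f\geq g_0$, and the volume form gives $\det D^2f=\det g_0$. Hence $\omega_\infty=\omega_P$. As the limit does not depend on the subsequence, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The set $B^\circ$ and the data $Y$, $A_p$, $X_t(U)$, $x$ were constructed in Sections \ref{s:model} and \ref{s:eq}. Part (1) is Proposition \ref{equation}, and part (2) is \eqref{top}.

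For part (3), put $r=(\lambda_tT)^{-1/2}$, so that $\lambda_t\omega_t=r^{-2}\eta_t$, $r\to0$ and $r^2T\to\infty$. By Theorem \ref{allscales}, Proposition \ref{blowup} applies with $x_t=x(y_t)$. It identifies the rescaled slabs with Euclidean balls. By Proposition \ref{gradient}, metric balls around $y_t$ are contained in such slabs.

For part (4), take $x_t=x(y_t)$, and let $(Z,d,\mathfrak m)$ be a pointed measured limit of $(X_t,\omega_t,T^{m/2}\mu_t,y_t)$. By (i), (ii) and Lemma \ref{measure}, this normalization of the measures is nondegenerate. The limit is an $\mathrm{RCD}(0,2n)$ space \cite{GMS}. By (ii) and \eqref{schwarz}, the map $\xi$ and the projective embeddings converge to a locally Lipschitz proper map
\[
\pi:Z\to\R^m\times Y .
\]
Let $Z^\circ=\pi^{-1}(\R^m\times Y^\reg)$. By Theorem \ref{B}, and since the periods of $\zeta$ tend to zero, $\pi$ maps $Z^\circ$ bijectively and locally isometrically onto $(\R^m\times Y^\reg,g_0+\omega_{Y,x_0})$. By Lemma \ref{measure} the open set $Z^\circ$ has full measure, so it is dense. It remains to show that $d$ agrees with the intrinsic distance $d^\circ$ of $Z^\circ$.

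Choose finitely many sections of a multiple of $\cL_{p_0}$ on $\cY$ whose common zero set meets $Y$ exactly in $Y^\sing$. Let $\psi$ be the logarithm of the sum of their squared norms, normalized so that $\psi\leq0$. By \eqref{schwarz}, $\Delta\psi\geq-C_R$ on $\{|\xi|<R\}$. Multiply this inequality by $(1-\psi)^{-1}$ times the square of a cutoff, and integrate by parts. We find that $\log(1-\psi)$ has uniformly bounded energy on balls.

In the limit this gives a function on $Z$ with locally finite energy which tends to $+\infty$ along $Z\setminus Z^\circ$. Its truncations provide cutoff functions which vanish near $Z\setminus Z^\circ$, tend to $1$ on $Z^\circ$, and have energy tending to zero on each ball.

Now let $z\in Z^\circ$ and $R>0$, and put $F=(R-d^\circ(z,\cdot))_+$ on $Z^\circ$. Using these cutoffs we see that $F\in W^{1,2}(Z)$, with $|\nabla F|\leq1$. By the Sobolev-to-Lipschitz property \cite{AGS}, $F$ is $1$-Lipschitz for $d$. Hence $d^\circ\leq d$, and the opposite inequality is clear. So $Z$ is the completion of $\R^m\times Y^\reg$, which is $\R^m\times Y_{x_0}$. The factor $Y_{x_0}$ is compact because $\pi$ is proper.
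\end{proof}

\end{document}
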